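\documentclass[a4paper,11pt,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{example}[equation]{Example}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\BM}{H^{\mathrm{BM}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bs}{\bar{\sigma}}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Verdier duality and decompositions of Euclidean spaces into closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
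\maketitle

\begin{abstract}
We study upper semicontinuous decompositions of manifolds into closed manifolds of a fixed dimension $n\geq 1$. We prove that $S^N$ decomposes into $n$-spheres if and only if $n+1$ divides $N+1$, and that no Euclidean space does. In contrast, for $n$ large and $N\geq 2n+9$, the space $\R^N$ decomposes into $n$-tori. This answers two questions of Daverman. The obstruction comes from a form of Smith theory in which Verdier duality replaces the group action. The construction starts from a torus bundle with acyclic total space.
\end{abstract}

\tableofcontents

\section{Introduction}

A theorem of Borel and Serre \cite{BS50} says that Euclidean space is not the total space of a fibre bundle whose fibre is a closed connected manifold of positive dimension. It is natural to ask what happens without local triviality. Some continuity must be kept, since Vogt \cite{Vog93} has constructed foliations of Euclidean spaces with all leaves compact. The standard condition is the following.

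\begin{definition}
A \textit{decomposition} of a manifold $M$ is a partition into compact connected subsets which is upper semicontinuous. This means that the quotient map $f:M\to B$ is closed, and hence proper.
\end{definition}

Such a map can be far from a bundle, even when all its fibres are homeomorphic.

\begin{example}\label{join}
Forgetting the first coordinate maps the join $S^n\ast S^N$ onto the cone on $S^N$. This map is a homeomorphism over the base of the cone, and all its other fibres are $n$-spheres. So a decomposition of $S^N$ into $n$-spheres extends to one of $S^{N+n+1}$, in which the new spheres shrink to points as they approach $S^N$. By induction, $S^N$ decomposes into $n$-spheres whenever $n+1$ divides $N+1$.
\end{example}

In his problem list \cite{Dav90}, Daverman asks for which $n$ and $N$ the sphere $S^N$ decomposes into $n$-spheres. He also asks whether a Euclidean space ever decomposes into closed $n$-manifolds with $n>0$. The closest earlier work concerns small codimension. Daverman \cite{Dav85} treated codimension one, and Daverman and Walsh \cite{DW85} codimension two. Daverman and Walsh \cite{DW87} and Snyder \cite{Sny91} used the Leray sheaf to study the case in which the codimension is small compared with the connectivity of the fibres. To our knowledge both questions have remained open in general.

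Write $\F=\Z/2$, and put $p_X(t)=\sum_q\dim H^q_c(X;\F)\,t^q$. Our first result has no restriction on the codimension and no tameness hypothesis.

\begin{theorem}\label{A}
Let $M$ be a manifold with $H_c^*(M;\F)$ finite dimensional. Suppose that $M$ has a decomposition into sets with the mod $2$ \v{C}ech cohomology of $S^n$, where $n\geq1$. Then
$$p_M(t)\equiv(1+t^n)\,A(t)\pmod{t^{n+1}-1}$$
for a polynomial $A$ with non-negative integer coefficients, and $A(0)\geq1$ if $M$ is compact and non-empty. In particular:
\begin{enumerate}[(i)]
\item $S^N$ decomposes into $n$-spheres if and only if $n+1$ divides $N+1$;
\item no Euclidean space decomposes into $n$-spheres;
\item if $M$ is closed and $n$ is odd, then $\chi(M)=0$.
\end{enumerate}
\end{theorem}

For general fibres, the second question has the opposite answer.

\begin{theorem}\label{B}
There is an integer $n_0$ such that, for all $n\geq n_0$ and $N\geq 2n+9$, the space $\R^N$ has a decomposition all of whose elements are homeomorphic to the $n$-torus.
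\end{theorem}

\begin{remark}
We do not determine the least $n$ for which some Euclidean space decomposes into closed $n$-manifolds. Theorem \ref{A} shows that it is at least $2$.
\end{remark}

Our proof of Theorem \ref{A} has a parallel in Volpe's proof of Verdier duality on conically smooth stratified spaces \cite{Vol22}. He writes the duality as Lurie's passage from a sheaf to its cosheaf of compactly supported sections \cite[Theorem 5.5.5.1]{Lur17}, followed by linear duality. At a singular point he then uses the fibre sequence
\begin{equation}\label{link}
\text{sections supported at the singularity}\longrightarrow\text{stalk}\longrightarrow\text{sections on the link},
\end{equation}
so that everything reduces to finiteness of the link. Land and Volpe \cite{LV26} apply related ideas to homology manifolds.

We use a sequence of the same form for the self-dual complex $Rf_*\F$ on the quotient $B$. Here no stratification is given and the links need not be spaces, so their finiteness has to be deduced from the duality. We show that the cohomology of the link of the degenerate set is generated by two classes over a nilpotent Euler class. The sequence (\ref{link}) then shows that the dual of $Rf_*\F$, taken on the degenerate set, has two-dimensional stalks. From this we prove that the degenerate set again satisfies duality, in a smaller dimension. It therefore behaves like the fixed set of a circle action, and we can argue by induction. The exact sequence we obtain is modelled on the Smith--Gysin sequence \cite[Chapter III]{Bre72}; compare also the singular fiberings of \cite{CD59}.

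For Theorem \ref{B} we also use a local computation. Collapsing an acyclic compact set in a manifold produces a point whose link is homologically a sphere, so duality survives while the fundamental group may change. We apply this to a torus bundle with monodromy $\SL_n(\Z)$ and acyclic total space. That bundle is the telescope of a homologically trivial self-map, a device we borrow from the fixed point free action of Conner and Montgomery \cite{CM62}.

\subsection{Linear overview}

Section 2 introduces spherical maps and shows that duality splits their top cohomology sheaf. Section 3 computes the cohomology of links, proves that the degenerate set inherits duality (Theorem \ref{smith}), and deduces Theorem \ref{A}. Section 4 proves Theorem \ref{B}, and is independent of the two preceding sections. It uses a vanishing theorem for the low degree homology of $\SL_n(\Z)$, which is proved in the appendix.

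\section{Duality for spherical maps}

The goal of this section is to construct a Smith--Gysin sequence without a group action. In this section and the next, spaces are locally compact, separable and metrizable. Cohomology is sheaf cohomology with coefficients in $\F$, and $\dim$ is cohomological dimension over $\F$. We refer to \cite{Bre97} for the standard facts.

\subsection{Cycles of top dimension}

The dualizing complex $\omega_X$ is the linear dual of the cosheaf of compactly supported cochains. Its hypercohomology is thus $\BM_q(X)=H^q_c(X)^\vee$, and we call the elements of this group \textit{cycles}. Cap products are given by $(x\cap\theta)(y)=\theta(x\cup y)$. For $T$ closed in $X$, the boundary map $\BM_q(X\setminus T)\to\BM_{q-1}(T)$ is denoted by $\partial$. It commutes with restriction to open subsets, with proper pushforward, and with cap product by classes on $X$.

Let $f:X\to B$ be proper with $\dim X<\infty$, and write $X_S=f^{-1}(S)$. The groups $\BM_*(X_V)$, for $V$ open, are the hypercohomology of the bounded below complex $Rf_*\omega_X$. Suppose that its stalks vanish in homological degrees above $s$. Then the groups $\BM_j(X_V)$ vanish for $j>s$, and $V\mapsto\BM_s(X_V)$ is a sheaf. In this case an $s$-cycle has a support in $B$. For $T\subseteq B$ closed, $\BM_s(X_T)$ is identified with the group of $s$-cycles supported in $T$.

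\begin{definition}
Fix $n\geq1$. A proper map $f:X\to B$ with $\dim X<\infty$ is \textit{spherical} if every fibre has the cohomology of $S^n$. We put $K=Rf_*\F$ and $\cR=R^nf_*\F$. A \textit{local generator} at $b\in B$ is a class $\sigma\in H^n(X_V)$, for a neighbourhood $V$ of $b$, whose restriction to the fibre over $b$ is non-zero.
\end{definition}

By proper base change, local generators exist, and they have a unique germ $\sigma_b\in K_b$. There is a triangle $\F\to K\to\cR[-n]$. A class $\sigma\in H^n(X_V)$ defines a section of $\cR$. Over the support of this section, which is closed in $V$, the sheaf $\cR$ is constant and $(1,\sigma)$ gives an isomorphism $\F\oplus\F[-n]\simeq K$. If the section is zero, then $\sigma$ is pulled back from $V$.

\begin{lemma}\label{dim}
Let $f$ be spherical and let $S\subseteq B$ be locally closed.
\begin{enumerate}[(i)]
\item The sheaf $\cR|_S$ is locally constant on a dense open subset of $S$.
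\item We have $\dim S\leq s-n$ if and only if $H^j_c(X_{S'})=0$ for all $j>s$ and all open $S'\subseteq S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology of a compact metrizable space is countable. Taking the supports of all classes in $H^n(X_{\overline V})$, with $V$ in a countable basis of relatively compact open sets, we cover $B$ by countably many compact sets $T$ over which $K\simeq\F\oplus\F[-n]$. Baire's theorem gives (i).

In (ii), the forward implication follows from the triangle above. Conversely, the vanishing passes to all locally closed subsets of $S$ by the long exact sequence. For $T'$ open in $T\cap S$, the group $H_c^{j-n}(T')$ is a summand of $H^j_c(X_{T'})$. So $\dim(T\cap S)\leq s-n$, and the countable sum theorem \cite[\S II.16]{Bre97} concludes the proof.
\end{proof}

\begin{lemma}\label{top}
Suppose that $\dim S\leq s-n$, and let $\theta\in\BM_s(X_S)$ be non-zero. Then the support of $\theta$ contains a point $y$ such that $f_*(\sigma_y\cap\theta)$ has non-zero germ at $y$.
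\end{lemma}

\begin{proof}
Regard $\theta$ as a cycle over its support $T$. By Lemma \ref{dim}, there is a point $y\in T$ whose local generator $\sigma$ generates $\cR$ on a neighbourhood of $y$ in $T$. Let $T'\subseteq T$ be a small open neighbourhood of $y$. Since $H^s_c(T')=0$, multiplication by $\sigma$ is an isomorphism $H_c^{s-n}(T')\to H^s_c(X_{T'})$. Hence $f_*(\sigma\cap\theta)$ is non-zero in $\BM_{s-n}(T')$. Finally, cycles of dimension $s-n$ on $T$ inject into those on $S$, and this also holds locally.
\end{proof}

\subsection{The degenerate set}

\begin{definition}
A spherical map is \textit{Poincar\'e of dimension $d$} if there is a cycle $\mu\in\BM_d(X)$ such that
$$\cap\,\mu:H^q(X_V)\longrightarrow\BM_{d-q}(X_V)$$
is an isomorphism for all $q$ and all open $V\subseteq B$. It is \textit{locally Poincar\'e} if this holds over a neighbourhood of each point, with $d$ allowed to vary.
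\end{definition}

The condition says that $\cap\,\mu:K\to Rf_*\omega_X[-d]$ is an isomorphism, so it can be checked on stalks. It holds when $X$ is a $d$-manifold. By Lemma \ref{dim}, it implies $\dim B\leq d-n$.

Let $j:U\hookrightarrow B$ be the largest open set on which $\cR$ is locally constant. It is dense, and $\cR|_U=\F$ canonically. Its complement $i:Z\hookrightarrow B$ is the \textit{degenerate set}.

\begin{proposition}\label{split}
Let $f$ be Poincar\'e of dimension $d$, and let $\sigma$ be a local generator at $z\in Z$. Over a sufficiently small neighbourhood $V$ of $z$, the class $\sigma$ vanishes on every fibre over $U$, and $f_*(\sigma\cap\mu)=0$.
\end{proposition}

\begin{proof}
Let $S\subseteq V$ be the support of $\sigma$, and put $\nu=f_*(\sigma\cap\mu)\in\BM_{d-n}(V)$. Over $V\setminus S$ we have $\sigma=f^*\tau$ for some $\tau$. Therefore $\nu$ restricts there to $\tau\cap f_*\mu$, which is zero because $\dim B<d$. So $\nu$ is a cycle on $S$.

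We have $H^d_c(X_S)=\sigma\cdot H_c^{d-n}(S)$. Define $\theta\in\BM_d(X_S)$ by $\theta(\sigma\cdot\alpha)=\nu(\alpha)$. Over $\interior S$ it agrees with $\mu$. By duality, the image of $\theta$ in $\BM_d(X_V)$ is $\phi\cap\mu$ for a locally constant function $\phi$ on $V$. This function is $1$ on $\interior S$ and $0$ outside $S$. Thus $\interior S=\phi^{-1}(1)$ is closed in $V$.

Now $z\notin\interior S$, since $z\in Z$. After shrinking $V$ we may therefore assume that $\interior S$ is empty. Then $\phi=0$, so $\theta=0$ and $\nu=0$. Moreover $S\cap U$ is open, so it is empty.
\end{proof}

It follows that the map $\cR\to j_*j^*\cR$ takes values in $j_!\F$. We obtain a morphism
\begin{equation}\label{r}
r:K\longrightarrow j_!\F[-n]
\end{equation}
which is integration along the fibre over $U$. As Proposition \ref{split} is local, $r$ exists whenever $f$ is locally Poincar\'e.

\begin{corollary}\label{gysin}
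Let $f$ be locally Poincar\'e, with $H^*_c(X)$ finite dimensional. Then $H^*_c(X_Z)$ is finite dimensional, and
$$p_X(t)\equiv p_{X_Z}(t)+(1+t^n)\sum_q\alpha_qt^q\pmod{t^{n+1}-1},$$
where $\alpha_q$ is the rank of $H^q_c(U)\to H^q_c(X)$.
\end{corollary}

\begin{proof}
Looking at stalks, we see that the fibre of $K\to j_!\F[-n]\oplus i_*i^*K$ is $j_!\F$. This gives an exact sequence
$$\cdots\to H^q_c(U)\to H^q_c(X)\to H_c^{q-n}(U)\oplus H^q_c(X_Z)\to H_c^{q+1}(U)\to\cdots.$$
Since $\dim U<\infty$, descending induction on $q$ shows that all terms are finite dimensional. Counting ranks,
$$p_X-p_{X_Z}=(1+t^{-1})\sum_q\alpha_qt^q+(t^n-t^{-1})\,p_U.$$
The result follows because $t^{-1}\equiv t^n$.
\end{proof}

\section{Smith theory}

To iterate Corollary \ref{gysin}, we must know that $X_Z\to Z$ is again locally Poincar\'e. This section proves that statement and deduces Theorem \ref{A}. In the first two subsections, $f$ is Poincar\'e of dimension $d$.

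\subsection{The cohomology of links}

For $V$ open, write $U_V=U\cap V$. Over $U$, the triangle $\F\to K\to\F[-n]$ defines an Euler class $e\in H^{n+1}(U)$ and Gysin sequences
$$H^q(U_V)\xrightarrow{f^*}H^q(X_{U_V})\xrightarrow{f_!}H^{q-n}(U_V)\xrightarrow{\;e\;}H^{q+1}(U_V).$$
There are similar sequences with compact supports, and $f_!$ is linear over $H^*(U_V)$. For dimension reasons, $f_!:H^d_c(X_U)\to H_c^{d-n}(U)$ is an isomorphism. So there is a unique $\mu_U\in\BM_{d-n}(U)$ with $\mu=\mu_U\circ f_!$ over $U$, and
\begin{equation}\label{push}
f_*(\eta\cap\mu)=f_!\eta\cap\mu_U\qquad\text{for }\eta\in H^*(X_{U_V}).
\end{equation}

\begin{lemma}\label{extend}
For every $\tau\in H^q(U_V)$, the class $f^*\tau$ extends to $X_V$.
\end{lemma}

\begin{proof}
Using (\ref{r}), define a functional on $H_c^{d-q}(X_V)$ by $x\mapsto\mu_U(\tau\cup r(x))$. By duality it equals $\hat\tau\cap\mu$ for some $\hat\tau\in H^q(X_V)$. Its restriction to $H_c^{d-q}(X_{U_V})$ is $f^*\tau\cap\mu$. By duality over $U_V$, the class $\hat\tau$ restricts to $f^*\tau$.
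\end{proof}

Fix $z\in Z$. Taking colimits over its open neighbourhoods $V$, put
$$\Lambda^q_z=\varinjlim H^q(U_V),\qquad E^q_z=\varinjlim H^q(X_{U_V}),\qquad P^q_z=\varinjlim\BM_{d-q}(X_{Z\cap V}).$$
By duality, the sequence (\ref{link}) becomes an exact sequence of $K_z$-modules
\begin{equation}\label{les}
P_z^q\longrightarrow K^q_z\longrightarrow E^q_z\xrightarrow{\;\delta\;}P_z^{q+1},\qquad\delta\eta=\partial(\eta\cap\mu).
\end{equation}

Suppose that $\sigma\in H^n(X_V)$ vanishes on the fibres over $U_V$. Then its restriction to $X_{U_V}$ is $f^*\bs$ for a unique $\bs\in H^n(U_V)$. By Proposition \ref{split}, this applies to $\sigma_z$ and gives an element $\bs_z\in\Lambda_z^n$. Let $a(z)$ and $b(z)$ be the least non-negative integers such that
$$e^{a(z)}=0\qquad\text{and}\qquad\bs_z\,e^{b(z)}=0\qquad\text{in }\Lambda_z.$$
They exist because $\dim U<\infty$. Clearly $b(z)\leq a(z)$, and $a(z)\geq1$ because $U$ is dense.

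\begin{proposition}\label{stalk}
Write $a=a(z)$ and $b=b(z)$.
\begin{enumerate}[(i)]
\item For $\tau\in\ker(e:\Lambda_z\to\Lambda_z)$, put $\Theta(\tau)=\delta\eta$, where $f_!\eta=\tau$. This gives a well-defined injective map of degree $n+1$, and
$$\sigma_z\cap\Theta(\tau)=\Theta(\bs_z\tau),\qquad f_*\Theta(\tau)=\partial(\tau\cap\mu_U).$$
\item The space $P_z$ has a basis of two elements, of degrees $a(n+1)$ and $n+b(n+1)$. The first is $\Theta(e^{a-1})$. The second is $\Theta(\bs_ze^{b-1})$ if $b\geq1$, and maps to $\sigma_z\in K_z$ if $b=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The images of $K_z$ and $\Lambda_z$ in $E_z$ coincide, by Proposition \ref{split} and Lemma \ref{extend}. The Gysin sequence therefore identifies the cokernel of $K_z\to E_z$ with $\ker e$. Together with (\ref{les}) and (\ref{push}), this proves (i).

It also shows that $\Lambda_z/e\Lambda_z$ is spanned by $1$ and $\bs_z$. So the elements $e^k$ for $k<a$ and $\bs_ze^k$ for $k<b$, which have distinct degrees, form a basis of $\Lambda_z$. Hence $\ker e$ has basis $e^{a-1}$, together with $\bs_ze^{b-1}$ when $b\geq1$. The kernel of $K_z\to E_z$ is zero if $b\geq 1$, and is spanned by $\sigma_z$ if $b=0$. Now (ii) follows from (\ref{les}).
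\end{proof}

\subsection{Duality on the degenerate set}

\begin{theorem}\label{smith}
Every point of $Z$ has a neighbourhood in $Z$ over which $f$ is Poincar\'e of some dimension $d'<d$.
\end{theorem}

\begin{proof}
Fix $z_0\in Z$. Let $q_0\geq1$ be the least integer such that $P_z^{q_0}\neq0$ for points $z$ arbitrarily close to $z_0$, the point $z_0$ itself being allowed. After shrinking $B$, we have $P^q_z=0$ for all $q<q_0$ and all $z\in Z$. Put $d'=d-q_0$. By Lemma \ref{dim}, $\dim Z\leq d'-n$. Define
$$W=\{w\in Z\mid\sigma_w\text{ acts non-trivially on }P_w^{q_0}\}.$$
By Lemma \ref{top}, the support of every non-zero $d'$-cycle over an open subset of $Z$ meets $W$. In particular $z_0$ lies in the closure of $W$.

At a point of $W$, the two degrees in Proposition \ref{stalk} are $q_0$ and $q_0+n$. This leaves two possibilities:
\begin{enumerate}[(I)]
\item $a=b$ and $q_0=a(n+1)$;
\item $n=1$, $a=b+1$ and $q_0=2a-1$.
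\end{enumerate}
Both the case and the value $a_0$ of $a$ are determined by $q_0$. By the minimality of $q_0$, we have $a(z)\geq a_0$ for all $z\in Z$.

\medskip
\noindent\textit{Step 1: $W$ is open in $Z$, and $f$ is Poincar\'e of dimension $d'$ over $W$.}
Let $w\in W$. Choose a neighbourhood $V$ such that $e^{a_0}=0$ on $U_V$, and a class $\eta$ over $U_V$ with $f_!\eta=e^{a_0-1}$. Then $a(z)=a_0$ for all $z\in Z\cap V$, so $\delta\eta$ has non-zero germ at each such point.

In case (I), the minimality of $q_0$ gives $b(z)=a_0$. Hence $\sigma_z\cap\delta\eta=\Theta(\bs_ze^{a_0-1})\neq0$, and we put $\theta=\delta\eta$. In case (II), we have $\delta\eta=\sigma\cap\theta$ near $w$, where $\sigma$ is a local generator at $w$ and $\theta$ represents the generator of $P_w^{q_0}$. Thus $\sigma$ and $\theta$ have non-zero germs at all nearby points of $Z$.

In both cases $\cap\,\theta:K_z\to P_z$ is an isomorphism for all $z\in Z$ near $w$. The germs of $\theta$ are the unique non-zero elements of the $P_z^{q_0}$. These local cycles therefore glue to a cycle $\theta_W\in\BM_{d'}(X_W)$, which proves the claim.

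\medskip
\noindent\textit{Step 2: $\theta_W$ extends to $X_Z$.}
Put $Z'=Z\setminus W$. There are no non-zero $d'$-cycles over open subsets of $Z'$, since their supports would meet $W$. So $\dim Z'\leq d'-1-n$ by Lemma \ref{dim}.

Suppose that $\partial\theta_W\in\BM_{d'-1}(X_{Z'})$ is non-zero. Lemma \ref{top} gives a point $y\in Z'$ and a local generator $\sigma$ at $y$ such that, for every small neighbourhood $V$ of $y$, the cycle
$$\nu=f_*(\sigma\cap\theta_W)\in\BM_{d'-n}(W\cap V)$$
has non-zero boundary in $Z'\cap V$. Take $V$ as in Proposition \ref{split}, and so small that $\sigma^2=0$. We will show that $\nu$ is the boundary in $W\cap V$ of a cycle $\lambda$ on $U_V$. The boundary of $\lambda$ in $Z\cap V$ is then an extension of $\nu$, which is a contradiction. Note that $\nu$ has top dimension, so it is determined by its germs.

In case (I), the germ of $\theta_W$ at $w$ is $\Theta(e^{a_0-1})$. By Proposition \ref{stalk}, we can take $\lambda=\bs e^{a_0-1}\cap\mu_U$.

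In case (II) with $a_0\geq2$, the germ of $\theta_W$ at $w$ is $\Theta(\bs_we^{a_0-2})$. The germ of $\bs$ at $w$ is either $0$ or $\bs_w$, so $\bs\bs_w=\bs^2$ in $\Lambda_w$. We can therefore take $\lambda=\bs^2e^{a_0-2}\cap\mu_U$.

There remains case (II) with $a_0=1$. Here $d'=d-1$, and the germ of $\theta_W$ at $w$ maps to $\sigma_w\in K_w$. Thus $\cR|_W$ is constant. So the set $W_1$ of points of $W\cap V$ at which $\sigma$ is non-zero is open and closed in $W\cap V$. Let $\theta_1$ be the cycle equal to $\theta_W$ over $W_1$ and to zero over the rest of $W\cap V$. Then $\nu=f_*(\sigma\cap\theta_1)$.

Put $V'=V\setminus Z'$. The image of $\theta_1$ in $\BM_{d-1}(X_{V'})$ is $x\cap\mu$ for some $x\in H^1(X_{V'})$. The classes $x$ and $\sigma$ define the same section of $\cR$ over $V'$, namely the one with support $W_1$. Hence $x=\sigma+f^*\tau$ for some $\tau\in H^1(V')$. The image of $\nu$ in $\BM_{d-2}(V')$ is then
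$$f_*\big((\sigma^2+\sigma\cup f^*\tau)\cap\mu\big)=\tau\cap f_*(\sigma\cap\mu)=0.$$
Since $V'\setminus W=U_V$, the required $\lambda$ exists by exactness.

\medskip
\noindent\textit{Step 3: $z_0\in W$.}
Let $\theta$ be an extension of $\theta_W$. Its germ at $z_0$ is non-zero, because $z_0$ is in the closure of $W$. In case (I), this forces $a(z_0)=a_0$. Then $z_0\in W$ by the computation in Step 1.

In case (II), we have $q_0=2b+1$ with $b=b(z_0)$. Let $\sigma$ be a local generator at $z_0$, and let $w\in W$ be close to $z_0$. If $b\geq1$, then near $z_0$ we have $\theta=\delta\eta$ with $f_!\eta=\bs e^{b-1}$. As $\theta$ is non-zero at $w$, so is $\sigma$. If $b=0$, then $\theta$ maps to $\sigma$ near $z_0$ and to $\sigma_w$ at $w$, with the same conclusion. Thus $\sigma\cap\theta$ has non-zero germs at points arbitrarily close to $z_0$, and hence at $z_0$. This means that $z_0\in W$, and Step 1 finishes the proof.
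\end{proof}

\subsection{Decompositions into spheres}

\begin{proof}[Proof of Theorem \ref{A}]
Let $N=\dim M$. The quotient map $f:M\to B$ is Poincar\'e of dimension $N$. Put $Z_0=B$, and let $Z_{k+1}$ be the degenerate set of $f^{-1}(Z_k)\to Z_k$. By Theorem \ref{smith}, each of these maps is locally Poincar\'e, of dimension at most $N-k$. A Poincar\'e map with non-empty base has dimension at least $n$, so $Z_k$ is eventually empty.

Adding the congruences of Corollary \ref{gysin} gives the asserted congruence. Suppose that $M$ is compact. The last non-empty $Z_k$ is compact and has empty degenerate set, so it contributes $\alpha_0\geq1$. Hence $A(0)\geq1$.

Setting $t=1$ shows that $p_M(1)=2A(1)$ is even, which proves (ii). For $M=S^N$ we get $A=1$, so $t^N\equiv t^n$ and $n+1$ divides $N+1$. The converse is Example \ref{join}, and this proves (i). For (iii), set $t=-1$.
\end{proof}

\section{Decompositions into tori}

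This section proves Theorem \ref{B}. From now on homology has integer coefficients unless others are indicated. Put $V=\Z^n$, with basis $e_1,\dots,e_n$, and $W_q=\Lambda^qV$.

Let $\Gamma$ be the Steinberg group $\mathrm{St}_n(\Z)$. For $n\geq5$ it is the universal central extension of $\SL_n(\Z)$, with kernel $\Z/2$ \cite[\S\S5, 10]{Mil71}. In particular it is finitely presented and $H_1(\Gamma)=H_2(\Gamma)=0$. We take $n\geq5$ so large that Proposition \ref{vanish} applies. The same vanishing then holds for the modules $W_q/2$. The spectral sequence of the central extension gives
\begin{equation}\label{gamma}
H_t(\Gamma;W_q)=0\qquad\text{for }t\leq2,\ 0<q<n.
\end{equation}

\subsection{An acyclic torus bundle}

\begin{lemma}\label{onto}
The ring map $\Z[\Gamma]\to R=\prod_{q=0}^{n-1}\End(W_q)$ is surjective.
\end{lemma}

\begin{proof}
The exterior algebra has the basis $e_S$, for $S\subseteq\{1,\dots,n\}$. An elementary matrix acts as $1+d_{ij}$. Here $d_{ij}$ replaces $j$ by $i$, up to sign, when $j\in S$ and $i\notin S$, and is zero otherwise. So $d_{ij}d_{ji}$ is the projection onto the span of those $e_S$ with $i\in S$ and $j\notin S$.

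If $S$ is non-empty and proper, the product of these projections over all $i\in S$ and $j\notin S$ is the projection onto $e_S$. Multiplying by the $d_{ij}$, we obtain all matrix units in the factors with $0<q<n$. The identity supplies the remaining factor.
\end{proof}

\begin{proposition}\label{selfmap}
There are a finite $2$-complex $Y$, a bundle $E\to Y$ with fibre $T^n$, and a bundle map $\Phi:E\to E$ covering a self-map of $Y$, such that $\Phi$ is an isomorphism on $\pi_1$ and is zero on reduced homology.
\end{proposition}

\begin{proof}
Let $Y_0$ be a finite presentation complex of $\Gamma$, and let $C_*$ be the cellular chain complex of its universal cover. We turn left modules into right modules by inverting group elements. The wedge pairing then identifies $W_{n-q}$ with the right module $W_q^\vee$, so $R$ is a sum of copies of the modules $W_q$.

By (\ref{gamma}), the complex $R\otimes_{\Z[\Gamma]}C_*$ has $H_1=0$, and its $H_0$ is the factor $\End(W_0)$, which is projective over $R$. Hence there is an $R$-linear projection $p$ from $R\otimes C_2$ onto $H_2(Y_0;R)$. Since $H_2(\Gamma;R)=0$ and $\Z[\Gamma]\to R$ is onto, the Hurewicz map $\pi_2(Y_0)\to H_2(Y_0;R)$ is onto.

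For each $2$-cell $c$, choose $s_c\in\pi_2(Y_0)$ mapping to $p(c)$. Modify the identity of $Y_0$ on the cell $c$ by $-s_c$. The resulting map $\phi_0$ is the identity on $\pi_1$ and acts on $R\otimes C_2$ as $1-p$. It is therefore zero on $H_2(Y_0;W_q)$ for all $q$.

Put $Y=Y_0\vee S^2$, and let $\iota\in\pi_2(Y)$ be the class of the new sphere. By Lemma \ref{onto}, choose $x\in\Z[\Gamma]$ acting on $W_1=V$ as the coordinate projection onto $e_1$, and as zero on all other $W_q$. Extend $\phi_0$ to $\phi:Y\to Y$ by $\iota\mapsto x\iota$. We have $H_2(Y;W_q)=H_2(Y_0;W_q)\oplus W_q\iota$. On this group $\phi_*$ is zero for $q\neq n-1$. For $q=n-1$ it is a projection onto the infinite cyclic group generated by $(e_2\wedge\dots\wedge e_n)\iota$.

Bundles over $Y$ with fibre $T^n$, structure group $T^n\rtimes\Gamma$ and the given monodromy are classified by $H^2(Y;V)$. Let $E$ correspond to the cocycle which vanishes on $Y_0$ and sends $\iota$ to $e_1$. This cocycle is $\phi$-invariant because $xe_1=e_1$. So $\phi$ is covered by a bundle map $\Phi$ which induces the identity on the local system $V$. The boundary map $\pi_2(Y)\to\pi_1(T^n)=V$ is onto. Thus $\pi_1(E)=\Gamma$, and $\Phi$ is an isomorphism on $\pi_1$.

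Consider the Serre spectral sequence $H_p(Y;W_q)\Rightarrow H_{p+q}(E)$. The column $p=1$ vanishes. The column $p=0$ consists of two copies of $\Z$, at $q=0$ and $q=n$. The only possible differential is
$$d^2:H_2(Y;W_{n-1})\longrightarrow H_0(Y;W_n)=\Z.$$
It is onto, because over $S^2$ the total space is $S^3\times T^{n-1}$, in which the fibre is null-homologous. By naturality $d^2\phi_*=d^2$. As $\phi_*$ is a projection of rank one, it follows that $\ker d^2=\ker\phi_*$. So the reduced homology of $E$ lies entirely in the column $p=2$, and $\Phi_*$ vanishes on it.
\end{proof}

\begin{corollary}\label{bundle}
There are an acyclic $(n+6)$-manifold $A$, which is the total space of a $T^n$-bundle, and compact connected submanifolds $A\supset E_1\supset E_2\supset\cdots$ of codimension zero, with the following properties. Each $E_k$ is a union of fibres, and $E_{k+1}\subset\interior E_k$. Each inclusion $E_{k+1}\to E_k$ is zero on reduced homology, and each inclusion $E_k\to A$ is an isomorphism on $\pi_1$.
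\end{corollary}

\begin{proof}
Take $Y$ to be a polyhedron in $\R^6$, with regular neighbourhood $Q$. By general position, $\phi$ is homotopic to a PL embedding $Y\to\interior Q$. Any two PL embeddings of a $2$-complex in $\R^6$ are ambient isotopic. So this embedding extends to an embedding $\psi:Q\to\interior Q$.

Extend the bundle $E$ over $Q$. Then $\psi$ is covered by a bundle embedding $\Psi:E\to\interior E$ which corresponds to $\Phi$ up to homotopy. Let $A$ be the direct limit of $\interior E$ under $\Psi$, and put $E_k=\Psi^k(E)$.
\end{proof}

\subsection{Removing the fundamental group}

We use three classical results.
\begin{enumerate}[(a)]
\item A locally compact metrizable space which is $LC^1$, and locally connected in integral \v{C}ech homology in all degrees, is $LC^k$ for all $k$ \cite{Hur35}. If it is finite dimensional, it is therefore an ANR.
\item Let $O$ be a connected finite dimensional ANR homology manifold of dimension at least $5$ which has a manifold point. Then $O\times\R^2$ is a manifold. Indeed, $O$ has a resolution by Quinn's theorem \cite{Qui87}. The product has the disjoint disks property by a theorem of Daverman, and Edwards' theorem applies \cite{Dav86}.
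\item A contractible manifold of dimension at least $5$ which is simply connected at infinity is homeomorphic to Euclidean space \cite{Sie68}. This applies to the product of $\R$ with a contractible open manifold of dimension at least $4$.
\end{enumerate}

Put $A'=A\times\R$ and $C=\bigcap_kE_k\times\{0\}$. Let $O=A'/C$, and let $o\in O$ be the image of $C$. The next lemma belongs to the theory of acyclic decompositions developed in \cite{DW83}. We include the proof.

\begin{lemma}\label{O}
The space $O$ is contractible, and $O\times\R^2$ is a manifold.
\end{lemma}

\begin{proof}
Put $N_0=A'$ and $N_k=E_k\times[-1/k,1/k]$ for $k\geq1$. The sets $N_k/C$ form a neighbourhood basis at $o$. Since $\pi_1(N_{k+1})\to\pi_1(N_k)$ is onto, every path in $N_k$ with ends in $N_{k+1}$ deforms into $N_{k+1}$ relative to its ends.

Take a loop in $N_k/C$ based at $o$. The part of it which lies outside $N_{k+1}/C$ is covered by finitely many disjoint subarcs which miss $o$ and have their ends in $N_{k+1}$. Deforming these subarcs moves the loop into $N_{k+1}/C$. We repeat this for $k+1,k+2,\dots$. The successive homotopies take place in smaller and smaller neighbourhoods of $o$, so together they form a null-homotopy. Thus $O$ is simply connected and $LC^1$.

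The maps $N_{k+1}\to N_k$ are zero on reduced homology for $k\geq1$. Hence $C$ is \v{C}ech acyclic, and $N_k/C$ has the \v{C}ech homology of $N_k$. So $O$ is locally connected in \v{C}ech homology. It is finite dimensional, being the union of a manifold and a point, and is therefore an ANR by (a). By the Vietoris--Begle theorem it is acyclic, and hence it is contractible.

Both $O$ and $A'$ are acyclic, and $O\setminus\{o\}=A'\setminus C$. Duality in $A'$ now gives
$$H_q(O,O\setminus\{o\})\cong H_q(A',A'\setminus C)\cong\check H^{\,n+7-q}(C).$$
This is $\Z$ for $q=n+7$ and zero otherwise. So $O$ is a homology manifold, and (b) applies.
\end{proof}

The complement of $o$ in $O$ is fibred by tori, which shrink as they approach $o$. It remains to replace the point $o$ by tori without creating homology.

\begin{proof}[Proof of Theorem \ref{B}]
Let $D=\R^{n+1}$, and let $G\cong T^n\times\R$ be an open tubular neighbourhood of an embedded $n$-torus in $D$. Let $A_0=A\times(1,2)$, regarded as an open subset of $O\setminus\{o\}$. Define
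$$M=(G\times O)\cup(D\times A_0)\subseteq D\times O.$$
By Lemma \ref{O}, this is a manifold of dimension $2n+8$.

The two open pieces intersect in $G\times A_0$. The inclusion $G\times A_0\to G\times O$ is a homology isomorphism, so $M$ has the homology of $D\times A_0$ and is acyclic. By van Kampen's theorem, $\pi_1(M)$ is the pushout of the two projections
$$\Z^n\longleftarrow\Z^n\times\Gamma\longrightarrow\Gamma,$$
which is trivial. Thus $M$ is contractible.

We partition $M$ into tori of two kinds. The first are the sets $\{x\}\times F$ contained in $M$, where $F$ is a fibre of the torus bundle $A'$ not contained in $C$. The second are the sets $T^n\times\{s\}\times\{o\}\subset G\times\{o\}$, for $s\in\R$.

To check upper semicontinuity, let $B'$ be the base of the bundle $A'$ with the image of $C$ collapsed to a point $o'$. The induced map $D\times O\to D\times B'$ is proper, and $M$ is the full preimage of an open set $M'$. Since $o\notin A_0$, we have $M'\cap(D\times\{o'\})=G\times\{o'\}$, so this set is closed in $M'$. The projection $G\to\R$ is proper. Hence collapsing the tori $T^n\times\{s\}\times\{o'\}$ defines a proper quotient map $M'\to B$. The composite $M\to B$ is proper, and its fibres are exactly the tori above.

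Finally, for $k\geq1$ the manifold $M\times\R^k$ carries the product decomposition. It is homeomorphic to $\R^{2n+8+k}$ by (c).
\end{proof}

\appendix

\section{Low degree homology of $\SL_n(\Z)$ with exterior coefficients}

For fixed $q$, stable vanishing of the homology of general linear groups with coefficients in $\Lambda^q$ goes back to Betley \cite{Bet89}. We need all $q$ at once, but only in degrees at most two. The proof combines the usual homological stability spectral sequence with an argument using commuting subgroups.

We use one external result. Consider the semisimplicial set whose $p$-simplices are the split injections $\Z^{p+1}\to\Z^n$ together with a choice of complement. It is $2$-connected for $n$ large (\cite{Cha84}; see also \cite[Section 5.3]{RW17}). For $p+1<n$, the group $G_n=\SL_n(\Z)$ acts transitively on its $p$-simplices, with stabilizer $G_{n-p-1}$.

\begin{proposition}\label{vanish}
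For all sufficiently large $n$, we have $H_t(G_n;\Lambda^q\Z^n)=0$ whenever $t\leq2$ and $0<q<n$.
\end{proposition}

\begin{proof}
For $t=0$ this holds for all $n\geq2$, by applying elementary matrices to the standard basis. Let $t\in\{1,2\}$, and assume the statement in smaller degrees. Write $L(n,q)=H_t(G_n;\Lambda^q\Z^n)$ for $0\leq q\leq n$, and put $L(n,q)=0$ for other $q$. The coefficient maps $w\mapsto w$ and $w\mapsto w\wedge e_{n+1}$ induce
$$\alpha:L(n,q)\to L(n+1,q),\qquad\beta:L(n,q)\to L(n+1,q+1).$$
The inverse transpose automorphism exchanges $q$ with $n-q$, and $\alpha$ with $\beta$, up to sign.

\medskip
\noindent\textit{Step 1: for $n$ large and all $q$, we have $L(n,q)=\alpha L(n-1,q)+\beta L(n-1,q-1)$.}
By symmetry we may assume $q\leq n/2$. The action above gives a spectral sequence
$$E^1_{p,s}=H_s(G_{n-p-1};\Lambda^q\Z^n),$$
which converges to $H_{p+s}(G_n;\Lambda^q\Z^n)$ for $p+s\leq2$. The image of the edge map from $E^1_{0,t}$ is the right-hand side of the claim. So it suffices to prove that $E^2_{p,t-p}=0$ for $1\leq p\leq t$.

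If $t=2$, then $E^1_{1,1}=0$, by the induction hypothesis and because $G_{n-2}$ is perfect. For $p\leq3$ we have $E^1_{p,0}=\Lambda^q\Z^{p+1}$, and the face maps are induced by deleting a coordinate. Inserting a zero in the first coordinate is an extra degeneracy. So $E^2_{1,0}=E^2_{2,0}=0$.

\medskip
\noindent\textit{Step 2: $\alpha\beta=\beta\alpha=0$.}
Both composites are restrictions of the map
$$L(m,q)\otimes\Z^2\longrightarrow L(m+2,q+1)$$
given by the wedge product with $\Z e_{m+1}\oplus\Z e_{m+2}$. This map is invariant under the copy of $\SL_2(\Z)$ acting on the last two coordinates, since that subgroup commutes with $G_m$. The coinvariants of $\Z^2$ vanish, so the map is zero.

\medskip
\noindent\textit{Step 3: for $m$ large and $0<q<m$, we have $\alpha^{m^2}L(m,q)=0$.}
Put $k=q+1$, and identify $\Z^{mk}$ with $\Z^m\otimes\Z^k$. For $v\in\Z^k$, let $i_v$ be the $q$-th exterior power of $w\mapsto w\otimes v$. It is equivariant for the homomorphism $g\mapsto g\otimes1$. So it sends a class $c\in L(m,q)$ to a class $c_v\in L(mk,q)$.

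The subgroup $1\otimes G_k$ commutes with $G_m\otimes1$. Hence $c_v$ is the same for all primitive vectors $v$. The map $v\mapsto i_v$ is a homogeneous polynomial of degree $q<k$. Therefore
$$\sum_{\emptyset\neq T\subseteq\{1,\dots,k\}}(-1)^{|T|}\,i_{v_T}=0,\qquad\text{where }v_T=\sum_{l\in T}e_l.$$
All the $v_T$ are primitive, and the signs add up to $-1$. It follows that $c_{e_1}=0$.

By the induction hypothesis and the K\"unneth theorem, projection to the first factor induces an isomorphism
$$H_t(G_m\times G_m^{k-1};\Lambda^q\Z^m)\longrightarrow L(m,q),$$
where only the first factor acts on the coefficients. The diagonal and the inclusion of the first factor are both sections of this projection, so they induce the same map. Thus $\alpha^{m(k-1)}c=c_{e_1}=0$.

\medskip
To conclude, fix $m$ so large that Step 3 holds for $m$ and Step 1 holds for all $n\geq m$. Let $n=m+l$ with $l\geq m^2$. By Steps 1 and 2,
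$$L(n,q)=\alpha^lL(m,q)+\beta^lL(m,q-l).$$
Let $0<q<n$. The first term vanishes for $q<m$ by Step 3, and trivially for $q>m$. For $q=m$ it vanishes by Step 2, because $L(m,m)=\beta L(m-1,m-1)$. The second term vanishes by symmetry.
\end{proof}

\begin{thebibliography}{Dav90}

\bibitem[Bet89]{Bet89}
S.~Betley. Vanishing theorems for homology of $Gl_nR$. \emph{J. Pure Appl. Algebra} 58, 1989.

\bibitem[BS50]{BS50}
A.~Borel and J.-P.~Serre. Impossibilit\'e de fibrer un espace euclidien par des fibres compactes. \emph{C. R. Acad. Sci. Paris} 230, 1950.

\bibitem[Bre72]{Bre72}
G.~E.~Bredon. \emph{Introduction to compact transformation groups}. Academic Press, 1972.

\bibitem[Bre97]{Bre97}
G.~E.~Bredon. \emph{Sheaf theory}. Second edition, Springer, 1997.

\bibitem[Cha84]{Cha84}
R.~Charney. On the problem of homology stability for congruence subgroups. \emph{Comm. Algebra} 12, 1984.

\bibitem[CD59]{CD59}
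P.~E.~Conner and E.~Dyer. On singular fiberings by spheres. \emph{Michigan Math. J.} 6, 1959.

\bibitem[CM62]{CM62}
P.~E.~Conner and D.~Montgomery. An example for $SO(3)$. \emph{Proc. Nat. Acad. Sci. U.S.A.} 48, 1962.

\bibitem[Dav85]{Dav85}
R.~J.~Daverman. Decompositions of manifolds into codimension one submanifolds. \emph{Compositio Math.} 55, 1985.

\bibitem[Dav86]{Dav86}
R.~J.~Daverman. \emph{Decompositions of manifolds}. Academic Press, 1986.

\bibitem[Dav90]{Dav90}
R.~J.~Daverman. Problems about finite-dimensional manifolds. In J.~van Mill and G.~M.~Reed, editors, \emph{Open problems in topology}. North-Holland, 1990.

\bibitem[DW83]{DW83}
R.~J.~Daverman and J.~J.~Walsh. Acyclic decompositions of manifolds. \emph{Pacific J. Math.} 109, 1983.

\bibitem[DW85]{DW85}
R.~J.~Daverman and J.~J.~Walsh. Decompositions into codimension-two manifolds. \emph{Trans. Amer. Math. Soc.} 288, 1985.

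\bibitem[DW87]{DW87}
R.~J.~Daverman and J.~J.~Walsh. Decompositions into submanifolds that yield generalized manifolds. \emph{Topology Appl.} 26, 1987.

\bibitem[Hur35]{Hur35}
W.~Hurewicz. Homotopie, Homologie und lokaler Zusammenhang. \emph{Fund. Math.} 25, 1935.

\bibitem[LV26]{LV26}
M.~Land and M.~Volpe. Homology manifolds via six functor formalisms. arXiv:2607.00236, 2026.

\bibitem[Lur17]{Lur17}
J.~Lurie. \emph{Higher algebra}. 2017.

\bibitem[Mil71]{Mil71}
J.~Milnor. \emph{Introduction to algebraic K-theory}. Princeton University Press, 1971.

\bibitem[Qui87]{Qui87}
F.~Quinn. An obstruction to the resolution of homology manifolds. \emph{Michigan Math. J.} 34, 1987.

\bibitem[RW17]{RW17}
O.~Randal-Williams and N.~Wahl. Homological stability for automorphism groups. \emph{Adv. Math.} 318, 2017.

\bibitem[Sie68]{Sie68}
L.~C.~Siebenmann. On detecting Euclidean space homotopically among topological manifolds. \emph{Invent. Math.} 6, 1968.

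\bibitem[Sny91]{Sny91}
D.~F.~Snyder. Partially acyclic manifold decompositions yielding generalized manifolds. \emph{Trans. Amer. Math. Soc.} 325, 1991.

\bibitem[Vog93]{Vog93}
E.~Vogt. Existence of foliations of Euclidean spaces with all leaves compact. \emph{Math. Ann.} 296, 1993.

\bibitem[Vol22]{Vol22}
M.~Volpe. Verdier duality on conically smooth stratified spaces. arXiv preprint, 2022.

\end{thebibliography}
\end{document}
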